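\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=false,pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sse}{\mathrm{ss}}

\title[UNIFORM HOMOTHETIES IN $\ell$-ADIC COHOMOLOGY]{CENTRES OF GALOIS IMAGES AND UNIFORM HOMOTHETIES IN \texorpdfstring{$\ell$}{l}-ADIC COHOMOLOGY}
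\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the homothety theorem of Bogomolov and Serre for every smooth projective variety over a number field and every cohomological degree. On the semisimplified $\ell$-adic cohomology, the Galois image meets the maximal compact subgroup of the centre of the connected monodromy group in a subgroup whose index is bounded independently of $\ell$. Consequently, the adelic image contains a fixed power of the weight cocharacter, and for large $\ell$ the image in positive degree contains every homothety congruent to $1$ modulo $\ell$. This uniformity is predicted by Serre's conjectures on motives. The proof uses neither the Mumford--Tate conjecture nor Larsen's maximality conjecture. It rests on a bound for the abelian quotients of a compact subgroup of an adjoint group whose reduction has full rank. As an application, we prove the Geyer--Jarden statements on invariants of random Galois automorphisms for $H^i(X_{\overline K},\Q/\Z(j))$ with $i\ne2j$, over every finitely generated field $K$ of characteristic zero.
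\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Scalar matrices in a Galois image govern much of the arithmetic of torsion points. For an abelian variety over a number field, Bogomolov showed that the image on the Tate module contains an open subgroup of the homotheties $\Z_\ell^\times$ \cite{Bog80}. Serre showed that its index is bounded as $\ell$ varies \cite{Ser86,Win02}. We prove such a bound for the semisimplified cohomology of an arbitrary smooth projective variety.

Serre's conjectures on motives predict this. They assert that the Galois image has bounded index in the integral points of the motivic Galois group, whose centre contains the weight cocharacter \cite[Section~10]{Ser94}; see also \cite{CM20}. Class field theory determines the image in the maximal torus quotient of the monodromy group. The difficulty is to lift from this quotient to the centre without knowing that the image is large in the derived group. The obstruction to lifting is an abelian quotient of the adjoint image. We show that such quotients have bounded exponent, using only two numerical invariants of the image modulo $\ell$.

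\medskip
\noindent\textbf{Compact groups of full residual rank.}
Let $V$ be a $\Q_\ell$-vector space of dimension $n$, let $G\subset\GL(V)$ be a connected reductive group with centre $Z$, and let $\Gamma\subset G(\Q_\ell)$ be a compact subgroup. Write $\overline V$ for the semisimplified reduction of a $\Gamma$-stable lattice and $\overline\Gamma$ for the image of $\Gamma$ in $\GL(\overline V)$. For large $\ell$, the elements of order $\ell$ in $\overline\Gamma$ determine a semisimple group $S\subset\GL(\overline V)$, the \emph{Nori envelope} (Subsection~\ref{subsec:nori}). We say that $\Gamma$ has \emph{full residual rank} if $S$ and $G^\der$ have the same rank, and the number of distinct weights of $S$ on $\overline V$ equals that of $G^\der$ on $V$. The dimension of $S$ may be smaller than that of $G^\der$. Let $\Gamma^+$ be the closed subgroup generated by the pro-$\ell$ subgroups of $\Gamma$.

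\begin{theorem}\label{thm:intro-group}
There are integers $\ell_0(n)$ and $c_0(n)$ with the following property. Suppose that $\ell\ge\ell_0(n)$ and that $\Gamma$ has full residual rank.
\begin{enumerate}
\item[(1)] The image of $\Gamma^+$ in $G/Z$ has no nontrivial finite abelian continuous quotient.
\item[(2)] For every $\gamma\in\Gamma$, one has $\gamma^{c_0(n)}\in(\Gamma\cap Z)\cdot\overline{[\Gamma,\Gamma]}$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{thm:intro-group} in Subsection~\ref{subsec:abelian-quotients}. The main step is Proposition~\ref{prop:no-trivial}, which shows that the reduction of $\Lie(G^\der)$ has no trivial composition factor.

\medskip
\noindent\textbf{Centres of Galois images.}
A \emph{variety} will be smooth, projective, geometrically connected and of positive dimension. Let $X$ be a variety over a number field $K$, and write $G_K=\Gal(\overline K/K)$. Fix $i\ge1$ and let $V_\ell=H^i(X_{\overline K},\Q_\ell)^\sse$ be the semisimplification, of dimension $n\ge1$. Let $\Gamma_\ell\subset\GL(V_\ell)$ be the image of $G_K$ and let $G_\ell$ be its Zariski closure. Denote by $C_\ell$ the maximal compact subgroup of the group of $\Q_\ell$-points of the centre of $G_\ell^\circ$. It consists of the central elements whose eigenvalues are units.

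\begin{theorem}\label{thm:intro-centre}
There is an integer $c\ge1$, depending only on $n$ and $i$, with the following properties.
\begin{enumerate}
\item[(1)] For all but finitely many $\ell$, the group $\Gamma_\ell$ contains $z^c$ for every $z\in C_\ell$.
\item[(2)] The index $[C_\ell:C_\ell\cap\Gamma_\ell]$ is finite for every $\ell$ and is bounded independently of $\ell$.
\item[(3)] The group $C_\ell$ contains the homotheties $\Z_\ell^\times$. Hence $[\Z_\ell^\times:\Z_\ell^\times\cap\Gamma_\ell]$ is bounded independently of $\ell$, and $1+\ell\Z_\ell\subset\Gamma_\ell$ for all but finitely many $\ell$.
\end{enumerate}
\end{theorem}

All degrees and all primes can be treated at once. Let $H_\ell=\bigoplus_jH^j(X_{\overline K},\Q_\ell)^\sse$. For $a\in\Z_\ell^\times$, let $w(a)$ act on the summand of degree $j$ by $a^j$.

\begin{theorem}\label{thm:intro-weight}
\leavevmode
\begin{enumerate}
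\item[(1)] There is an integer $c\ge1$, depending only on the dimension and the Betti numbers of $X$, such that for all but finitely many $\ell$ the image of $G_K$ in $\GL(H_\ell)$ contains $w(a^c)$ for every $a\in\Z_\ell^\times$.
\item[(2)] There is an integer $c'\ge1$ such that the image of $G_K$ in $\prod_\ell\GL(H_\ell)$ contains $w(a^{c'})$ for every $a\in\widehat\Z^\times$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:intro-centre} and~\ref{thm:intro-weight} are proved in Subsections~\ref{subsec:proof-centre} and~\ref{subsec:weight}. Corollary~\ref{cor:open} extends the adelic statement to the compactly supported cohomology of any separated scheme of finite type. The semisimplification is conjecturally superfluous, and it is not needed for homotheties of order prime to $\ell$ (Proposition~\ref{prop:teichmuller}).

\medskip
\noindent\textbf{Invariants of random automorphisms.}
Now let $K$ be finitely generated over $\Q$, and give $G_K^e$ its Haar measure. For a $G_K$-module $M$ and $\sigma=(\sigma_1,\dots,\sigma_e)\in G_K^e$, let $M^\sigma$ be the subgroup fixed by every $\sigma_k$. Geyer and Jarden conjectured the following three statements when $M$ is the torsion of an abelian variety \cite{GJ78}, which is the case $i=j=1$.

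\begin{theorem}\label{thm:intro-random}
Let $X$ be a variety over $K$ whose $i$-th Betti number is nonzero, and let $M=H^i(X_{\overline K},\Q/\Z(j))$ with $i\ne2j$. The following hold for almost all $\sigma\in G_K^e$.
\begin{enumerate}
\item[(1)] For every $\ell$, the $\ell$-primary part of $M^\sigma$ is finite.
\item[(2)] If $e=1$, then $M^\sigma$ has an element of order $\ell$ for infinitely many primes $\ell$.
\item[(3)] If $e\ge2$, then $M^\sigma$ is finite.
\end{enumerate}
\end{theorem}

\medskip
\noindent\textbf{Relation to earlier work.}
For abelian varieties, Theorem~\ref{thm:intro-centre}(3) is Serre's theorem. Its proof in \cite{Win02} uses Faltings' theorems and combines class field theory with Nori's theory, and we keep the last two ingredients. For a general variety, the conclusion of Theorem~\ref{thm:intro-group} holds whenever the Galois image is maximal in Larsen's sense. Maximality is known for a set of primes of density one \cite{Lar95}. For all large primes it is known for monodromy of type A, for abelian varieties and for hyperk\"ahler varieties \cite{HL16,HL20}, and it is open in general. We replace it by Hui's theorem on formal characters \cite[Theorem~A]{Hui15}, which gives full residual rank for all large $\ell$. Homotheties of bounded index \emph{modulo} $\ell$ can be read off from the reductive envelopes of \cite{Hui15}. They do not formally lift to $1+\ell\Z_\ell$ (Example~\ref{ex:no-lift}), and Theorem~\ref{thm:intro-group}(1) supplies this lifting. The comparison of Nori's Lie algebra with the reduction of $\Lie(G)$ through logarithms follows Larsen \cite{Lar10}.

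In positive characteristic the homothety theorem is false \cite{Zar07}. Baril Boudreau and Petersen construct central elements that replace homotheties there \cite{BP26}. Like them, we recognize a central element by its determinants on the simple summands.

For abelian varieties in characteristic zero, parts (1) and (3) of Theorem~\ref{thm:intro-random} are due to Jacobson and Jarden \cite{JJ01}. Part (2) is due to Zywina over number fields \cite{Zyw16} and to Jarden and Petersen in general \cite{JP19}. Chen has announced the remaining cases for abelian varieties in positive characteristic \cite{Che26}. We use homotheties as in \cite{JJ01} and completely split primes as in \cite{Zyw16}. In place of the algebraic monodromy groups of those papers, we use a count in an arbitrary finite linear group (Proposition~\ref{prop:coset}).

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:finite} collects the properties of Nori envelopes. Section~\ref{sec:compact} proves the statement on compact groups, and Section~\ref{sec:centres} combines it with class field theory. Section~\ref{sec:random} treats random automorphisms and ends with examples and with a comparison with Serre's conjecture.

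\section{Preliminaries on finite linear groups}\label{sec:finite}

In Sections~\ref{sec:finite} and~\ref{sec:compact}, the prime $\ell$ is assumed to be large in terms of $n$ alone.

\subsection{Nori envelopes}\label{subsec:nori}
Let $H\subset\GL_n(\F_\ell)$ be a subgroup acting semisimply, and let $H^+$ be the normal subgroup generated by its elements of order $\ell$. For such an element $u$, put $u^t=\exp(t\log u)$. The entries of $u^t$ are polynomials in $t$ of degree less than $n$. The \emph{Nori envelope} $S\subset\GL_{n,\F_\ell}$ is the connected group generated by the one parameter subgroups $t\mapsto u^t$. It has the same invariant subspaces as $H^+$, so it is reductive. Being generated by unipotent subgroups, it is semisimple. Let $\widetilde S$ be its simply connected cover and let $\mathfrak s=\Lie(S)$.

\begin{theorem}[Nori]\label{thm:nori}
\leavevmode
\begin{enumerate}
\item[(1)] The group $H^+$ is the image of $\widetilde S(\F_\ell)$. In particular, it is perfect.
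\item[(2)] The space $\mathfrak s$ is spanned by the elements $\log u$ with $u\in H$ of order $\ell$.
\end{enumerate}
\end{theorem}

This is \cite[Theorems~A and~B]{Nor87}, together with the fact that $\widetilde S(\F_\ell)$ is generated by unipotent elements \cite[Theorem~12.4]{Ste68}.

\begin{lemma}\label{lem:nori-properties}
\leavevmode
\begin{enumerate}
\item[(1)] The $H^+$-module $\mathfrak s$ has no trivial composition factor.
\item[(2)] Let $c_1=n!\,(n+3)!$. For every $h\in H$, the element $h^{c_1}$ is the product of an element of $H^+$ and an element of $H$ that centralizes $H^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The entries of $\Ad(u^t)$ are polynomials in $t$ of degree less than $2n$, and $2n<\ell$. Thus a subspace stable under $H^+$ is stable under $S$, and $S$ acts trivially on every subquotient on which $H^+$ does. For large $\ell$, the module $\mathfrak s\otimes\overline\F_\ell$ is the direct sum of the Lie algebras of the simple factors of $S$. Each of them is a nontrivial simple $S$-module.

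(2) Conjugation by $h$ is an automorphism of $S$ over $\F_\ell$. Its outer class is a permutation of fewer than $n$ simple roots. Hence $h^{n!}$ acts through an element of $S^{\mathrm{ad}}(\F_\ell)$. The cokernel of $\widetilde S(\F_\ell)\to S^{\mathrm{ad}}(\F_\ell)$ embeds in the first Galois cohomology group of the centre of $\widetilde S$. By the classification, this centre is killed by $(n+3)!$. So $h^{c_1}$ acts on $S$ as an element of $H^+$ does, by Theorem~\ref{thm:nori}(1).
\end{proof}

\subsection{Elements with many eigenvalues}

\begin{lemma}\label{lem:many-eigenvalues}
Let $d$ be the number of distinct weights of $S$ on $\overline\F_\ell^{\,n}$. Then $H^+$ contains an element of order prime to $\ell$ with $d$ distinct eigenvalues.
\end{lemma}

\begin{proof}
For a matrix $x$, consider the Hankel matrix $(\operatorname{tr}x^{a+b})_{0\le a,b<n}$. It equals $ADA^{\mathrm t}$, where $A$ is the Vandermonde matrix of the distinct eigenvalues of $x$ and $D$ is the diagonal matrix of their multiplicities. Since $\ell>n$, its rank is the number of distinct eigenvalues. Therefore some $d\times d$ minor $f(x)$, a polynomial of degree at most $2n^2$, does not vanish identically on $S$.

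By \cite[Proposition~2.2]{Bor91}, there are $u_1,\dots,u_k\in H$ of order $\ell$ such that the map $(t_1,\dots,t_k)\mapsto u_1^{t_1}\cdots u_k^{t_k}$ is surjective onto $S$. Its composite with $f$ is a nonzero polynomial of degree less than $2n^3<\ell$ in each variable. It is thus nonzero at some point of $\F_\ell^k$. This gives an element of $H^+$ with at least $d$ distinct eigenvalues, and no element of $S$ has more. Its semisimple part is a power of it and has the required properties.
\end{proof}

\section{Compact groups of full residual rank}\label{sec:compact}

An element $g$ of a compact subgroup of $\GL_N(\Q_\ell)$ is \emph{pro-$\ell$} if $g^{\ell^k}\to1$. Every element $g$ is the product of a pro-$\ell$ element and an element of finite order prime to $\ell$, both in the closure of $\langle g\rangle$.

\subsection{Lattice chains and logarithms}
Let $E$ be a nonzero $\Q_\ell$-vector space of dimension at most $N$ and let $\Delta\subset\GL(E)$ be compact. Choose $\Delta$-stable lattices $\Lambda_0\supset\cdots\supset\Lambda_m=\ell\Lambda_0$ with simple successive quotients, so that $m\le N$. Extend the chain to all indices by $\Lambda_{j+m}=\ell\Lambda_j$. Put
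\[
\overline E=\bigoplus_{0\le j<m}\Lambda_j/\Lambda_{j+1},
\qquad
\mathfrak A_k=\{x\in\End(E)\mid x\Lambda_j\subset\Lambda_{j+k}\text{ for all }j\}.
\]
Then $\mathfrak A_k\mathfrak A_{k'}\subset\mathfrak A_{k+k'}$ and $\ell\mathfrak A_k=\mathfrak A_{k+m}$, and $\mathfrak A_0/\mathfrak A_1$ embeds in $\End(\overline E)$. For $k\ge1$, let $\Delta_k=\Delta\cap(1+\mathfrak A_k)$. The group $\Delta_1$ is pro-$\ell$ and is the kernel of the action on $\overline E$.

\begin{lemma}\label{lem:log}
Suppose that $\ell>N^2+N$.
\begin{enumerate}
\item[(1)] If $g\in\Delta$ has unipotent image $\overline g\in\GL(\overline E)$, then $\log g$ converges to an element of $\Lie(\Delta)\cap\mathfrak A_0$ whose image in $\End(\overline E)$ is $\log\overline g$.
\item[(2)] If $g\in\Delta_k$ with $k\ge1$, then $\log g\equiv g-1\pmod{\mathfrak A_{k+1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=g-1$, and write $v=v_\ell(j)$, so that $j\ge\ell v$. In (1) we have $x^N\in\mathfrak A_1$, hence $x^j/j\in\mathfrak A_{\lfloor j/N\rfloor-Nv}$. The index tends to infinity with $j$ and is at least $1$ for $j\ge N$. This gives convergence and the congruence. Since $g^{\ell^k}\to1$, the element $\log g=\ell^{-k}\log(g^{\ell^k})$ lies in $\Lie(\Delta)$. In (2) we have $x^j/j\in\mathfrak A_{jk-Nv}$, and $jk-Nv\ge k+1$ for $j\ge2$.
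\end{proof}

\subsection{Composition factors of the adjoint representation}
For the rest of this section, let $\Gamma\subset G(\Q_\ell)$ have full residual rank. Let $r$ be the common rank of $S$ and $G^\der$, and let $d$ be the common number of weights. Write $\mathfrak g=\Lie(G)=\mathfrak z\oplus\mathfrak g'$, with $\mathfrak z=\Lie(Z)$ and $\mathfrak g'=\Lie(G^\der)$. Theorem~\ref{thm:intro-group} is trivial when $\mathfrak g'=0$, so we assume $\mathfrak g'\ne0$.

Let $P$ be the kernel of $\Gamma\to\overline\Gamma$. It is pro-$\ell$, and $\Gamma^+$ is the inverse image of $\overline\Gamma^+$. If $E$ is a representation of $\Gamma$ and $L\subset E$ is a stable lattice, then $P$ acts trivially on each composition factor of the $\Gamma^+$-module $L/\ell L$. By the Brauer--Nesbitt theorem, the class $[E]$ of $L/\ell L$ in the Grothendieck group of $\F_\ell[\overline\Gamma^+]$-modules is independent of any choice of $\Gamma^+$-stable lattice.

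\begin{lemma}\label{lem:regular}
There is an element $a\in\Gamma^+$ of finite order prime to $\ell$ whose fixed space on $\mathfrak g'$ has dimension $r$.
\end{lemma}

\begin{proof}
Take $\overline a\in\overline\Gamma^+$ as in Lemma~\ref{lem:many-eigenvalues} and lift it to an element $a\in\Gamma^+$ of finite order prime to $\ell$. Then $a$ has $d$ distinct eigenvalues on $V$. The image of $\Gamma^+$ in the commutative group $(G/G^\der)(\Q_\ell)$ is topologically generated by pro-$\ell$ elements, so it is pro-$\ell$. Hence $a\in G^\der$.

Let $T$ be a maximal torus of $G^\der$ over $\overline\Q_\ell$ containing $a$. It has $d$ distinct weights on $V$, so these weights take distinct values at $a$. Every root of $T$ is the quotient of two distinct weights, because $\mathfrak g'\subset\End(V)$. Thus no root is trivial at $a$, and the fixed space is $\Lie(T)$.
\end{proof}

\begin{proposition}\label{prop:no-trivial}
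The trivial module does not occur in $[\mathfrak g']$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:log}(1) to $\Gamma$ acting on $V$. The image of the lattice $\mathfrak g\cap\mathfrak A_0$ in $\End(\overline V)$ contains $\log u$ for every $u\in\overline\Gamma$ of order $\ell$. By Theorem~\ref{thm:nori}(2), it contains $\mathfrak s$. So the composition factors of $\mathfrak s$ occur in $[\mathfrak g]=[\mathfrak z]+[\mathfrak g']$, counted with multiplicity. The action on $\mathfrak z$ is trivial, while $\mathfrak s$ has no trivial factor by Lemma~\ref{lem:nori-properties}(1). Consequently, $[\mathfrak g']$ is the class of $\mathfrak s\oplus N$ for some semisimple $\overline\Gamma^+$-module $N$.

Let $a$ be as in Lemma~\ref{lem:regular}. Its order is prime to $\ell$, so taking $a$-invariants is exact and commutes with reduction of lattices. This gives
\[
r=\dim(\mathfrak g')^a=\dim\mathfrak s^{\overline a}+\dim N^{\overline a}.
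\]
The semisimple element $\overline a$ lies in a maximal torus of $S$, so $\dim\mathfrak s^{\overline a}\ge r$. Hence $N^{\overline a}=0$, and $N$ has no trivial factor either.
\end{proof}

\subsection{Abelian quotients of the adjoint image}\label{subsec:abelian-quotients}
We identify $G/Z$ with its image under $\Ad:G\to\GL(\mathfrak g')$. Its Lie algebra $\mathfrak a\subset\End(\mathfrak g')$ is isomorphic to $\mathfrak g'$ as a representation of $\Gamma$.

\begin{proposition}\label{prop:perfect}
Every continuous homomorphism $\psi$ from $\Ad(\Gamma^+)$ to a finite abelian group is trivial.
\end{proposition}

\begin{proof}
Use the lattice chain for $\Delta=\Ad(\Gamma^+)$ acting on $E=\mathfrak g'$, with $N=n^2$. For $k\ge1$, the map $g\mapsto g-1$ induces an injective $\Delta$-equivariant homomorphism $\Delta_k/\Delta_{k+1}\to\mathfrak A_k/\mathfrak A_{k+1}$. By Lemma~\ref{lem:log}, its image lies in
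\[
(\mathfrak a\cap\mathfrak A_k)/(\mathfrak a\cap\mathfrak A_{k+1}).
\]
This is a quotient of the reduction of a stable lattice in $\mathfrak a\simeq\mathfrak g'$. By Proposition~\ref{prop:no-trivial}, the $\Delta$-module $\Delta_k/\Delta_{k+1}$ has no trivial composition factor.

Suppose that $\psi$ is nontrivial on $\Delta_1$. By continuity there is a largest $k$ for which it is nontrivial on $\Delta_k$. Since $\psi$ is invariant under conjugation, it exhibits a nonzero quotient of $\Delta_k/\Delta_{k+1}$ with trivial action. This is impossible, so $\psi$ factors through $\Delta/\Delta_1$. The normal pro-$\ell$ subgroup $\Ad(P)$ acts trivially on $\overline E$ and hence lies in $\Delta_1$. Thus $\Delta/\Delta_1$ is a quotient of $\overline\Gamma^+$, which is perfect by Theorem~\ref{thm:nori}(1).
\end{proof}

\begin{proposition}\label{prop:centralizer}
Let $\delta\in\Gamma$ have finite order prime to $\ell$, and suppose that its image in $\overline\Gamma$ centralizes $\overline\Gamma^+$. Then $\delta^{(n^2)!}\in Z$.
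\end{proposition}

\begin{proof}
For $g\in\Gamma^+$, the elements $g\delta g^{-1}$ and $\delta$ are congruent modulo $P$ and generate complements of $P$ in $P\langle\delta\rangle$. By the Schur--Zassenhaus theorem, $g\delta g^{-1}=p\delta p^{-1}$ for some $p\in P$. So every element of $\overline\Gamma^+$ has a lift that commutes with $\delta$. Choose such a lift for each element of order $\ell$. These lifts are pro-$\ell$, and they generate a subgroup $\Theta\subset\Gamma^+$ that maps onto $\overline\Gamma^+$.

Let $M$ be the identity component of the centralizer of $\delta$ in $G$. It is reductive, and it contains $Z$ and $\delta$ because $\delta$ lies in a maximal torus of $G$. Let $\mathfrak c$ be the intersection of $\mathfrak g'$ with the Lie algebra of the centre of $M$. The full centralizer of $\delta$ acts on $\mathfrak c$ through its finite group of components. Since $\dim\mathfrak c\le n$ and $\ell>n+1$, the group $\GL(\mathfrak c)$ has no element of order $\ell$. Hence $\Theta$ acts trivially on $\mathfrak c$.

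If $\mathfrak c\ne0$, the reduction of a stable lattice in $\mathfrak g'$ contains a nonzero vector fixed by $\Theta$. Then so does one of its composition factors under $\Gamma^+$. As $\Theta$ maps onto $\overline\Gamma^+$, this factor is trivial, contrary to Proposition~\ref{prop:no-trivial}. Therefore $\mathfrak c=0$, and $\Ad(M)$ is semisimple. Its central element $\Ad(\delta)$ acts on each simple summand of $\mathfrak g'\otimes\overline\Q_\ell$ by a scalar of determinant one. These summands have dimension at most $n^2$, so $\Ad(\delta)^{(n^2)!}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-group}]
Part (1) is Proposition~\ref{prop:perfect}. By compactness, it shows that the closure of $[\Gamma^+,\Gamma^+]$ maps onto $\Ad(\Gamma^+)$. Thus
\begin{equation}\label{eq:plus}
\Gamma^+\subset(\Gamma\cap Z)\cdot\overline{[\Gamma,\Gamma]}.
\end{equation}
For (2), let $\gamma\in\Gamma$. By Lemma~\ref{lem:nori-properties}(2), $\gamma^{c_1}\in\Gamma^+\delta$ for some $\delta\in\Gamma$ whose image centralizes $\overline\Gamma^+$. The pro-$\ell$ part of $\delta$ lies in $\Gamma^+$, so we may assume that $\delta$ has finite order prime to $\ell$. Since $\Gamma^+$ is normal, Proposition~\ref{prop:centralizer} gives $\gamma^{c_1(n^2)!}\in\Gamma^+(\Gamma\cap Z)$. In view of \eqref{eq:plus}, we can take $c_0(n)=c_1(n^2)!$.
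\end{proof}

\section{Centres of Galois images}\label{sec:centres}

Let $X$, $i$, $V_\ell$, $\Gamma_\ell$ and $G_\ell$ be as in Theorem~\ref{thm:intro-centre}. Replacing $K$ by a finite extension shrinks $\Gamma_\ell$ and changes neither $V_\ell$ nor $G_\ell^\circ$. The inverse image of $G_\ell^\circ$ in $G_K$ is independent of $\ell$, by a theorem of Serre \cite[Proposition~6.14]{LP92}. We may therefore assume that every $G_\ell$ is connected.

\subsection{Residual rank and determinants}
The \emph{formal character} of a reductive subgroup of $\GL_n$ is the character group of a maximal torus together with the multiset of weights, taken up to isomorphism.

\begin{theorem}[{Hui \cite[Theorem~A(i)]{Hui15}}]\label{thm:hui}
For all sufficiently large $\ell$, the Nori envelope of the image of $G_K$ on $H^i(X_{\overline K},\F_\ell)^\sse$ has the same formal character as $G_\ell^\der\subset\GL(V_\ell)$.
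\end{theorem}

For large $\ell$, the groups $H^*(X_{\overline K},\Z_\ell)$ are torsion free, by comparison with singular cohomology. Then $H^i(X_{\overline K},\F_\ell)^\sse=\overline V_\ell$, and Theorem~\ref{thm:hui} shows that $\Gamma_\ell$ has full residual rank.

Write $V_\ell\otimes\overline\Q_\ell=W_1\oplus\cdots\oplus W_t$ with each $W_s$ simple under $G_\ell$, or equivalently under $\Gamma_\ell$.

\begin{proposition}\label{prop:cft}
Let $c_2$ be the factorial of $n!\,(in)^n$. Suppose that $\ell$ is unramified in $K$ and that $X$ has good reduction at every place above $\ell$. For every $z\in C_\ell$, there is $\gamma\in\Gamma_\ell$ with
\[
\det(\gamma\mid W_s)=\det(z\mid W_s)^{c_2}\qquad(1\le s\le t).
\]
\end{proposition}

\begin{proof}
Let $\mathbf T$ be the torus over $\Z_\ell$ obtained from $\mathbf G_m$ by restriction of scalars from $\mathcal O_K\otimes\Z_\ell$. Its character group $X^*(\mathbf T)$ has a basis indexed by the embeddings $\tau:K\to\overline\Q_\ell$. Let $\mathrm{Art}:\mathbf T(\Z_\ell)=\prod_{v\mid\ell}\mathcal O_v^\times\to G_K^{\mathrm{ab}}$ be the reciprocity map.

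The representation $V_\ell$ is crystalline above $\ell$, with Hodge--Tate weights of absolute value at most $i$ \cite{Fal89}. So the character $\chi_s=\det W_s$ is crystalline. A crystalline character is algebraic on the whole group of units, with exponents given up to sign by its labelled Hodge--Tate weights; see \cite[Chapter~III, Appendix]{Ser68} and \cite[Appendix~B]{Con11}. Thus
\[
\chi_s(\mathrm{Art}(x))=\xi_s(x)=\prod_\tau\tau(x)^{m_{s,\tau}},
\qquad |m_{s,\tau}|\le in.
\]
Let $Y_0\subset X^*(\mathbf T)$ be the span of the $\xi_s$, and let $Y$ be its saturation. The index $[Y:Y_0]$ divides a nonzero minor of the matrix $(m_{s,\tau})$, which has at most $n$ rows. Hence $c_2Y\subset Y_0$.

We claim that $\xi_s\mapsto\det(z\mid W_s)$ defines a homomorphism $\varphi:Y_0\to\overline\Z_\ell^\times$. Suppose that $\sum_sa_s\xi_s=0$, and let $\chi=\prod_s\chi_s^{a_s}$. Then $\chi$ is unramified above $\ell$. It is ramified at finitely many other places $v$, and $\mathcal O_v^\times$ has finite image at each of them. Finiteness of the class number shows that $\chi$ has finite image. But $\chi$ is the restriction of the algebraic character $\prod_s(\det W_s)^{a_s}$ of the connected group $G_\ell$, in which $\Gamma_\ell$ is dense. This algebraic character is therefore trivial. Evaluating it at $z$ proves the claim.

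The group $\Gal(\overline\Q_\ell/\Q_\ell)$ permutes the isomorphism classes of the $W_s$, since $V_\ell$ is defined over $\Q_\ell$. It follows that $Y_0$ and $Y$ are stable under this group. As $z$ is a $\Q_\ell$-point, $\varphi$ is equivariant. Thus $y\mapsto\varphi(c_2y)$ is a $\Z_\ell$-point of the quotient torus $\mathbf T'$ of $\mathbf T$ with character group $Y$. The kernel of $\mathbf T\to\mathbf T'$ is a torus because $Y$ is saturated. By Lang's theorem and Hensel's lemma, our point lifts to some $x\in\mathbf T(\Z_\ell)$. Take for $\gamma$ the image of any element of $G_K$ lifting $\mathrm{Art}(x)$.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:proof-centre}
The next lemma is a classical observation of Deligne.

\begin{lemma}\label{lem:scalars}
The group $G_\ell$ contains the scalar matrices.
\end{lemma}

\begin{proof}
Take a geometric Frobenius element at a place of good reduction not above $\ell$, with residue field $\F_q$. Its semisimple part $F$ lies in $G_\ell$. The eigenvalues $\alpha_1,\dots,\alpha_n$ of $F$ have complex absolute value $q^{i/2}\ne1$ \cite{Del74}. Hence $\prod_k\alpha_k^{m_k}=1$ implies $\sum_km_k=0$. So every character of the diagonal torus that kills $F$ also kills the scalars. The scalars therefore lie in the Zariski closure of $\langle F\rangle$.
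\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-centre}]
(1) Let $\ell$ be large enough for Theorem~\ref{thm:intro-group}, Theorem~\ref{thm:hui} and Proposition~\ref{prop:cft}. Given $z\in C_\ell$, choose $\gamma$ as in Proposition~\ref{prop:cft}. By Theorem~\ref{thm:intro-group}(2), we can write $\gamma^{c_0}=z'\delta$, where $c_0=c_0(n)$, the element $z'\in\Gamma_\ell$ is central in $G_\ell$, and $\delta\in\overline{[\Gamma_\ell,\Gamma_\ell]}$. Since $\det(\delta\mid W_s)=1$, the central element $z'z^{-c_0c_2}$ acts on each $W_s$ by a scalar of determinant one. Its $n!$-th power is trivial. Thus $z^c=(z')^{n!}\in\Gamma_\ell$ for $c=c_0c_2\,n!$.

(2) The group $C_\ell$ is the product of a pro-$\ell$ group and a finite diagonalizable group of order prime to $\ell$, which has at most $n$ generators. If $\ell\nmid c$, its subgroup of $c$-th powers has index at most $c^n$. With (1), this bounds the index for all but finitely many $\ell$. For each remaining $\ell$, the representation $V_\ell$ is Hodge--Tate above $\ell$ \cite{Fal89}. Bogomolov's theorem then says that $\Gamma_\ell$ is open in $G_\ell(\Q_\ell)$ \cite{Bog80}, so the index is finite.

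(3) Lemma~\ref{lem:scalars} gives $\Z_\ell^\times\subset C_\ell$. The other assertions follow from (1) and (2), since every element of $1+\ell\Z_\ell$ is a $c$-th power in $\Z_\ell^\times$ when $\ell\nmid c$.
\end{proof}

\subsection{The weight cocharacter}\label{subsec:weight}
A family of representations $(\rho_\ell)$ of a profinite group $\Pi$ is \emph{independent} if $\Pi\to\prod_\ell\rho_\ell(\Pi)$ is surjective. This property passes to quotients of the images. We use the following theorem, due to Serre over number fields \cite{Ser13} and to Gajda and Petersen in general \cite{GP13}.

\begin{theorem}\label{thm:independence}
Let $U$ be a separated scheme of finite type over a finitely generated field $K$ of characteristic zero, and let $q\ge0$. The representations $H^q_c(U_{\overline K},\Q_\ell)$ are independent on some open subgroup of $G_K$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:intro-weight}]
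Let $d=\dim X$ and let $E$ be an elliptic curve over $K$. Put $X'=X\times E\times\mathbf P^{d+1}$ and $k=2d+2$. Write $H^j=H^j(X_{\overline K},\Q_\ell)^\sse$. Tensor products of semisimple representations in characteristic zero are semisimple. So the K\"unneth formula shows that $H^k(X'_{\overline K},\Q_\ell)^\sse$ has the direct summands
\[
H^j\Bigl(\frac{j-k}2\Bigr)\quad(j\text{ even}),
\qquad
H^j\otimes H^1(E_{\overline K},\Q_\ell)^\sse\Bigl(\frac{j+1-k}2\Bigr)\quad(j\text{ odd}).
\]
Suppose that $\sigma\in G_K$ acts on $H^k(X'_{\overline K},\Q_\ell)^\sse$ by a scalar $b$, and on $\Q_\ell(-1)$ by $t$. The summand with $j=0$ gives $b=t^{d+1}$. For even $j$, it follows that $\sigma$ acts on $H^j$ by $t^{j/2}$. For odd $j$ with $H^j\ne0$, it acts on both tensor factors by scalars, whose product is $t^{(j+1)/2}$. The square of the scalar on the second factor is its determinant $t$. In both cases $\sigma^2$ acts on $H^j$ by $t^j$. Hence $\sigma^k$ acts on $H_\ell$ by $w(b)$.

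Part (1) now follows from Theorem~\ref{thm:intro-centre}(1) and~(3), applied to $X'$ in degree $k$. For (2), use Theorem~\ref{thm:independence} to pass to a finite extension of $K$ over which the representations $H^k(X'_{\overline K},\Q_\ell)$ are independent. Over this extension, Theorem~\ref{thm:intro-centre}(3) gives one exponent $c'$ that works for every $\ell$. By independence, for each $a\in\widehat\Z^\times$ a single $\sigma$ acts by $a_\ell^{c'}$ for all $\ell$. Then $\sigma^k$ acts by $w(a^{c'})$.
\end{proof}

\begin{corollary}\label{cor:open}
Let $U$ be a separated scheme of finite type over a number field $K$. There is an integer $c\ge1$ with the following property. For every $a\in\widehat\Z^\times$, some $\sigma\in G_K$ acts by $a_\ell^{cm}$ on each simple constituent of weight $m$ of $H_c^*(U_{\overline K},\Q_\ell)$, for all $\ell$ and $m$.
\end{corollary}

\begin{proof}
Choose a dense smooth affine open subscheme of $U_{\mathrm{red}}$ and a smooth projective compactification of it. The two excision sequences and induction on $\dim U$ give a finite extension $L/K$ and finitely many varieties over $L$, independent of $\ell$, whose cohomology contains every simple $G_L$-constituent of $H_c^*(U_{\overline K},\Q_\ell)$. A constituent of weight $m$ occurs in degree $m$. A simple $G_K$-module is semisimple under $G_L$, so it suffices to apply Theorem~\ref{thm:intro-weight}(2) to the product of these varieties.
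\end{proof}

\section{Invariants of random automorphisms}\label{sec:random}

Let $K$ be finitely generated over $\Q$ and let $X$ be a variety over $K$. Fix $i\ne2j$, and let $T_\ell$ be $H^i(X_{\overline K},\Z_\ell(j))$ modulo torsion, of rank $n\ge1$. No semisimplification is taken in this section.

\subsection{Homotheties of order prime to \texorpdfstring{$\ell$}{l}}

\begin{proposition}\label{prop:teichmuller}
There is an integer $c\ge1$ such that, for all but finitely many $\ell$, the image of $G_K$ in $\GL(T_\ell)$ contains the scalar $\zeta^c$ for every $\zeta\in\mu_{\ell-1}(\Z_\ell)$.
\end{proposition}

\begin{proof}
Spread $X$ out over a smooth integral $\Q$-scheme with function field $K$. By smooth and proper base change, the image of $G_K$ contains the Galois image attached to a closed fibre. So we may assume that $K$ is a number field. The module $\Q_\ell(-1)$ occurs in degree two. Thus Theorem~\ref{thm:intro-weight}(1) gives an integer $c_3$ such that, for large $\ell$ and each $\zeta$, some $\sigma$ acts on $(T_\ell\otimes\Q_\ell)^\sse$ by $b=\zeta^{c_3(i-2j)}$. Then $\sigma$ acts on $T_\ell$ by $bu$ with $u$ unipotent. Since $b^\ell=b$, the powers $(bu)^{\ell^k}$ converge to $b$. The image is closed, so we can take $c=c_3|i-2j|$.
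\end{proof}

\subsection{Split elements in a coset}
Put $B=n^{n^2}$.

\begin{lemma}\label{lem:separation}
Let $A$ be a finite group and let $m\le n$. For $1\le k\le m$, let $\chi_k:A\to\overline\F_\ell^\times$ be a character and let $\alpha_k\in\overline\F_\ell^\times$. There is a subgroup $A'\subset A$ of index at most $B$ such that at least half of the elements $s\in A'$ satisfy
\[
\alpha_k\chi_k(s)=\alpha_{k'}\chi_{k'}(s)
\quad\Longrightarrow\quad
\alpha_k=\alpha_{k'}\ \text{ and }\ \chi_k|_{A'}=\chi_{k'}|_{A'}
\]
for all $k$ and $k'$.
\end{lemma}

\begin{proof}
As long as some $\chi_k/\chi_{k'}$ has nontrivial image of order at most $n^2$, replace the group by the kernel of this character. Each of the fewer than $n^2/2$ pairs is used at most once, so the resulting subgroup $A'$ has index at most $B$. If $\chi_k/\chi_{k'}$ is trivial on $A'$, the implication is clear. Otherwise the equation on the left holds for a proportion less than $n^{-2}$ of $A'$. Summing over the pairs gives the lemma.
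\end{proof}

We recall the theorem of Larsen and Pink \cite[Theorem~0.2]{LP11}. A finite subgroup $A\subset\GL_N(\F_\ell)$ has normal subgroups $A_1\supset A_2\supset A_3$ with the following properties. The index $[A:A_1]$ is at most a constant $J(N)$, the quotient $A_1/A_2$ is a product of finite simple groups of Lie type in characteristic $\ell$, the quotient $A_2/A_3$ is abelian of order prime to $\ell$, and $A_3$ is an $\ell$-group.

\begin{proposition}\label{prop:coset}
For $n,c\ge1$ there is $\kappa>0$ with the following property, for $\ell$ large in terms of $n$. Let $H\subset\GL_n(\F_\ell)$ be a subgroup normalized by a semisimple element $y\in\GL_n(\F_\ell)$. Suppose that the eigenvalues of $y$ lie in $(\F_\ell^\times)^c$, and that no element of $yH$ has more distinct eigenvalues than $y$. Then at least $\kappa|H|$ elements of $yH$ have all their eigenvalues in $(\F_\ell^\times)^c$.
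\end{proposition}

\begin{proof}
Let $V_1,\dots,V_r$ be the eigenspaces of $y$, with eigenvalues $\alpha_1,\dots,\alpha_r$. The centralizer $C$ of $y$ in $H$ is the subgroup preserving every $V_k$.

\textit{Step 1. Semisimple elements of $C$.} Let $s\in C$ have order prime to $\ell$. Diagonalize $y$ and $s$ simultaneously over $\overline\F_\ell$. Apply Lemma~\ref{lem:separation} to the $n$ diagonal entries of $y$ and the $n$ diagonal characters of $\langle s\rangle$. If the resulting subgroup $A'$ did not act by scalars on some $V_k$, an element of $yA'$ would have more than $r$ distinct eigenvalues. Hence $s^{B!}$ is scalar on every $V_k$.

\textit{Step 2. A triangular subgroup of bounded index.} Let $A$ be the image of $C$ in $\prod_k\GL(V_k)/\F_\ell^\times$, which embeds in $\GL_{n^2}(\F_\ell)$ by conjugation on $\bigoplus_k\End(V_k)$. By Step~1, every element of order prime to $\ell$ in a subquotient of $A$ has order dividing $B!$. A simple group of Lie type in characteristic $\ell\ge5$ has an element of order $(\ell-1)/2$. For $\ell>2B!+1$, the Larsen--Pink filtration of $A$ therefore has $A_1=A_2$. By the Schur--Zassenhaus theorem, $A_2/A_3$ lifts to a diagonalizable subgroup, so its order is at most $(B!)^{n^2}$. Thus the inverse image $C_1\subset C$ of $A_3$ has index bounded in terms of $n$. On each $V_k$, the group $C_1$ is conjugate into the product of the scalars and the unitriangular matrices. So $s\in C_1$ has a single eigenvalue $\chi_k(s)$ on $V_k$, and $\chi_k:C_1\to\F_\ell^\times$ is a character.

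\textit{Step 3. Counting conjugates.} Let $C_2\subset C_1$ be the subgroup on which every $\chi_k$ takes values in $(\F_\ell^\times)^c$. Its index is at most $c^n$. Let $\Xi$ be the set of elements $ys$ with $s\in C_2$ for which the $r$ numbers $\alpha_k\chi_k(s)$ are distinct. Lemma~\ref{lem:separation} gives $|\Xi|\ge|C_2|/2B\ge\kappa'|C|$, where $\kappa'>0$ depends only on $n$ and $c$.

For $h\in H$, the set $h\Xi h^{-1}$ is contained in $yH$, and its elements have all their eigenvalues in $(\F_\ell^\times)^c$. The generalized eigenspaces of any such element are $hV_1,\dots,hV_r$. This unordered set determines the coset $hC$ up to at most $n!$ choices. Letting $h$ run through representatives of $H/C$, we obtain at least $[H:C]\,|\Xi|/n!\ge\kappa'|H|/n!$ distinct elements.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:intro-random}}
Let $\overline\rho_\ell$ be the representation on $T_\ell/\ell T_\ell$. The $\ell$-primary part of $M$ is an extension of a finite group by $T_\ell\otimes\Q_\ell/\Z_\ell$, and $M[\ell]=T_\ell/\ell T_\ell$ for large $\ell$.

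Spread $X$ out over a normal integral scheme $\mathcal S$ of finite type over $\Z$ with function field $K$. For a closed point $x\in\mathcal S$ of residue characteristic different from $\ell$, the characteristic polynomial $P_x$ of geometric Frobenius on $T_\ell$ has rational coefficients and is independent of $\ell$. Its roots have weight $i-2j\ne0$ \cite{Del74}. By the Chebotarev theorem, the Frobenius elements are dense in $\pi_1(\mathcal S[1/\ell])$, also after shrinking $\mathcal S$ \cite[Chapter~9]{Ser12}.

\begin{proof}[Proof of (1)]
The function $g\mapsto\det(1-g)$ is analytic on the image of $G_K$ in $\GL(T_\ell)$, which is a compact $\ell$-adic Lie group. It is nonzero at Frobenius elements, so it vanishes on no nonempty open set. Its zero set therefore has measure zero. If $\det(1-\sigma_1\mid T_\ell)\ne0$, the $\ell$-primary part of $M^\sigma$ is finite. There are only countably many $\ell$.
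\end{proof}

\begin{proof}[Proof of (3)]
By Proposition~\ref{prop:teichmuller}, for large $\ell$ the image of $\overline\rho_\ell$ contains the group of scalars $D=(\F_\ell^\times)^c$. Each coset of $D$ has at most $n$ elements with eigenvalue $1$. Thus the set of $\sigma\in G_K^e$ with $M^\sigma[\ell]\ne0$ has measure at most $(nc/(\ell-1))^e$. For $e\ge2$ these bounds are summable. By the Borel--Cantelli lemma, $M^\sigma[\ell]=0$ for all but finitely many $\ell$, for almost all $\sigma$. Now apply (1).
\end{proof}

\begin{proof}[Proof of (2)]
Let $U$ be the disjoint union of $X\times\mathbf A^1$ and $\mathbf A^1\times\mathbf G_m^i$. Then
\[
H_c^{i+2}(U_{\overline K},\Q_\ell)=H^i(X_{\overline K},\Q_\ell)(-1)\oplus\Q_\ell(-1),
\]
and the image of $\overline\rho_\ell$ is a quotient of the image on this space. By Theorem~\ref{thm:independence}, the $\overline\rho_\ell$ are independent on an open subgroup of $G_K$. An open subgroup of a product contains almost all factors. After discarding finitely many $\ell$, we may therefore assume that they are independent on an open \emph{normal} subgroup $\Delta$. Shrink $\mathcal S$ so that $G_K/\Delta$ is a quotient of $\pi_1(\mathcal S)$. Put $H=\overline\rho_\ell(\Delta)$. Proposition~\ref{prop:teichmuller}, applied over the fixed field of $\Delta$, gives $c$ such that $D=(\F_\ell^\times)^c\subset H$ for large $\ell$.

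Fix a coset $\gamma\Delta$. Among the closed points $x$ whose Frobenius class in $G_K/\Delta$ contains $\gamma\Delta$, choose one, $x_0$, for which $P_x$ has the largest number $r$ of distinct roots. By the Chebotarev theorem, every element of $\overline\rho_\ell(\gamma\Delta)$ has characteristic polynomial $P_x\bmod\ell$ for some such $x$. So it has at most $r$ distinct eigenvalues.

Let $\mathcal P$ be the set of sufficiently large primes that split completely in the splitting field of $P_{x_0}(T^c)$. Then $\sum_{\ell\in\mathcal P}1/\ell$ diverges. For $\ell\in\mathcal P$, the Frobenius class at $x_0$ gives an element $y\in\overline\rho_\ell(\gamma\Delta)$ with exactly $r$ distinct eigenvalues, all in $D$. As $\ell>[G_K:\Delta]$, the unipotent part of $y$ lies in $H$. We may thus replace $y$ by its semisimple part. By Proposition~\ref{prop:coset}, at least $\kappa|H|$ elements of $yH$ have their eigenvalues in $D$. They meet at least $\kappa|H|/|D|$ cosets of $D$, and each of these cosets contains an element with eigenvalue $1$.

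Hence, for $\sigma$ distributed uniformly in $\gamma\Delta$, the event $M^\sigma[\ell]\ne0$ has probability at least $\kappa/\ell$. These events are independent for $\ell\in\mathcal P$. By the second Borel--Cantelli lemma, infinitely many of them occur almost surely. This holds on each of the finitely many cosets of $\Delta$.
\end{proof}

\subsection{Examples}

\begin{example}[Homotheties modulo $\ell$ need not lift]\label{ex:no-lift}
For $m\ge1$, let $\Gamma\subset\GL_2(\Z_\ell)$ consist of the matrices congruent modulo $\ell^m$ to $\zeta\cdot\operatorname{diag}(a,1)$ for some $\zeta\in\mu_{\ell-1}$ and $a\in\Z_\ell^\times$. This group is open, has surjective determinant, and contains all homotheties modulo $\ell$. Its group of homotheties is $\mu_{\ell-1}(1+\ell^m\Z_\ell)$, of index $\ell^{m-1}$. The Nori envelope is trivial while $G^\der=\mathrm{SL}_2$, so $\Gamma$ does not have full residual rank.
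\end{example}

\begin{example}[Projective spaces]\label{ex:projective}
For $X=\mathbf P^d_\Q$ and $i=2d$, one has $n=1$ and $\Gamma_\ell=(\Z_\ell^\times)^d$. So the exponent in Theorem~\ref{thm:intro-centre} must depend on $i$. The action on $H^{2d}(X_{\overline\Q},\Q/\Z(d))=\Q/\Z$ is trivial, so the hypothesis $i\ne2j$ cannot be removed from Theorem~\ref{thm:intro-random}.
\end{example}

\begin{remark}[Comparison with Serre's conjecture]
Serre's conjectures predict more than we prove. They give the exponent $c=1$ in Theorem~\ref{thm:intro-weight}(1), they include the semisimplicity of $H^i(X_{\overline K},\Q_\ell)$, and they assert that the image is also large in the derived group. We prove none of these three statements. Our results bound the index in the centre for every variety and every degree, which is the form in which Serre's theorem holds for abelian varieties. When $H^i(X_{\overline K},\Q_\ell)$ is not known to be semisimple, the assertion about $1+\ell\Z_\ell$ is established only on its semisimplification.
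\end{remark}

\end{document}
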